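\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\e{\mathrm e}
\def\P{\mathbf P}\def\W{\mathbf W}\def\T{\mathbf T}\def\Q{\mathbf Q}
\def\M{\mathcal M}\def\V{\mathcal V}\def\I{\mathcal I}\def\J{\mathcal J}
\def\RR{\mathcal R}\def\CC{\mathcal C}
\def\dist{\operatorname{dist}}\def\dens{\operatorname{dens}}
\def\size{\operatorname{size}}\def\lac{\mathrm{lac}}

\title[Uniform estimates in the full range]{The full range of uniform estimates for multi-linear operators with modulation symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Muscalu, Tao and Thiele proved that $n$-linear multiplier forms singular along a line obey $L^p$ estimates which remain uniform as the line degenerates, provided all exponents lie between $2$ and $\infty$. We prove these estimates for all exponents between $1$ and $\infty$, which is the exact range, for every $n\ge3$ and in every dimension. We also determine, up to its boundary, the range of uniform estimates with target $L^p$, $p\le1$. Finally, we show that the direct analogue for singular subspaces of rank $k\ge2$ is false.
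\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge3$ and $d\ge1$, and write $\e(\theta):=\exp(2\pi\sqrt{-1}\,\theta)$. A bounded function $m$ on
$$\Gamma:=\{\xi\in(\R^d)^n:\xi_1+\dots+\xi_n=0\}$$
defines an operator and a form on Schwartz functions by
\begin{align*}
T_m(f_1,\dots,f_{n-1})(x)&:=\int m(\xi)\,\e(-x\cdot\xi_n)\prod_{i<n}\hat f_i(\xi_i)\,d\xi_1\dots d\xi_{n-1},\\
\Lambda_m(f_1,\dots,f_n)&:=\int T_m(f_1,\dots,f_{n-1})\,f_n .
\end{align*}
We study the inequality
\begin{equation}\label{holder}
|\Lambda_m(f_1,\dots,f_n)|\le C\prod_{i=1}^n\|f_i\|_{p_i},\qquad \sum_{i=1}^n\frac1{p_i}=1,
\end{equation}
for multipliers which are singular along a subspace. Let $\Delta$ be the diagonal of $(\R^d)^n$, and let $N_0$ be a large integer depending only on $n$ and $d$.

\begin{definition}
Let $K\ge1$. We call $m$ \emph{$K$-admissible} if $m(\xi)=\tilde m(L_1^{-1}\xi_1,\dots,L_n^{-1}\xi_n)$, where the $L_i$ are invertible real matrices with
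$$L_1+\dots+L_n=0,\qquad \|L_i\|\,\|L_i^{-1}\|\le K,$$
and
\begin{equation}\label{symbol}
|\partial^\alpha\tilde m(\tau)|\le\dist(\tau,\Delta)^{-|\alpha|}\qquad(\tau\notin\Delta,\ |\alpha|\le N_0).
\end{equation}
\end{definition}

No relation between the norms of different $L_i$ is assumed. If $d=1$, the $L_i$ are non-zero numbers $v_i$ with sum zero, and $m$ is singular along the line spanned by $v$. Up to a constant factor this is the class of Muscalu, Tao and Thiele, see \cite[Section 2]{MTT}. For $d>1$ the formulation is that of Fraccaroli, Saari and Thiele \cite{FST}. Our starting point is the following result.

\begin{theorem}[\cite{MTT}]\label{old}
If $d=1$ and $2<p_i<\infty$ for all $i$, then \eqref{holder} holds for admissible $m$ with a constant independent of $v$.
\end{theorem}

For fixed $v$, estimates for all $1<p_i<\infty$ are due to Lacey and Thiele \cite{LT} for the bilinear Hilbert transform, and to Muscalu, Tao and Thiele \cite{MTT1} for general $n$. Uniform estimates for the bilinear Hilbert transform were obtained by Thiele \cite{Th}, Grafakos and Li \cite{GL}, and Li \cite{Li}. The full range was reached by Oberlin and Thiele \cite{OT} in a Walsh model and then by Uraltsev and Warchalski \cite{UW}. Theorem \ref{old} was extended to $d>1$ in \cite{FST}, for $n=3$ and $2<p_i<\infty$. For $n\ge4$ we know of no improvement of Theorem \ref{old}. The recent papers \cite{DP} and \cite{Va} treat endpoints and exactly degenerate subspaces respectively, for a fixed singular set.

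We remove the restriction on the exponents.

\begin{theorem}\label{main}
Let $n\ge3$, $d\ge1$, $K\ge1$, and let $1\le p_i\le\infty$ with $\sum1/p_i=1$. Then \eqref{holder} holds for all $K$-admissible $m$, with $C$ depending only on $n,d,K$ and the exponents, if and only if $1<p_i<\infty$ for every $i$.
\end{theorem}

If the way in which the $L_i$ degenerate is restricted, then $T_m$ also maps into spaces below $L^1$. The complete statement is as follows.

\begin{theorem}\label{quasi}
Let $1<p_1,\dots,p_{n-1}<\infty$, $1/p:=\sum_{i<n}1/p_i$ and $\I\subseteq\{1,\dots,n-1\}$. Assume that
\begin{equation}\label{range}
\sum_{i<n}\min\Big(\frac12,\frac1{p_i'}\Big)>\frac12\qquad\text{and}\qquad\sum_{i\in\I}\frac1{p_i}<1 .
\end{equation}
Then
$$\|T_m(f_1,\dots,f_{n-1})\|_p\le C\prod_{i<n}\|f_i\|_{p_i}$$
for all $K$-admissible $m$ such that $\|L_i\|\le K\|L_n\|$ for $i\notin\I$. Here $C$ depends only on $n,d,K$ and the exponents. The conclusion is false if either inequality in \eqref{range} is strictly reversed.
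\end{theorem}

The positive part of Theorem \ref{main} is the case $\I=\{1,\dots,n-1\}$. Indeed, if $p>1$ then at most one $p_i$ is less than $2$, so the first condition in \eqref{range} is automatic. That condition is the one found in \cite{MTT1} for a fixed line. Thus nothing is lost by asking for uniformity as long as $\|L_n\|$ is comparable to the largest norm. For $n=3$, $d=1$, $\I=\emptyset$ and $v=(\beta,1,-1-\beta)$, $0<\beta\le1$, we recover the main theorem of \cite{UW}, with its range $p>2/3$, for the whole symbol class. For $n=3$, $d=2$ we obtain uniform bounds for the bilinear Beurling transforms of \cite{FST} for all $1<p_i<\infty$. We do not decide the cases of equality in \eqref{range}, and we do not study the dependence on $K$.

The authors of \cite{MTT} also raise the problem of singular subspaces of dimension $k>1$. The direct analogue of admissibility is to replace the diagonal by a fixed non-degenerate subspace. For $k<n/2$ each resulting form is bounded, by \cite{MTT1}. Uniformity, however, always fails.

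\begin{theorem}\label{rank}
Let $d=1$ and $2\le k\le n-2$, and let $V\subset\R^n$ be a $k$-dimensional subspace which is a graph over every set of $k$ coordinates. Consider $m(\xi)=\tilde m(\xi_1/v_1,\dots,\xi_n/v_n)$, where $v\in V^\perp$ has non-zero entries and $\tilde m$ obeys \eqref{symbol} with $V$ in place of $\Delta$. There are no exponents $1\le p_i\le\infty$ for which \eqref{holder} holds uniformly in $v$ and $\tilde m$.
\end{theorem}

Our example is not invariant under translations along $V$, and the question remains open for symbols with that invariance.

In \cite{MTT} every function is localized to the coarsest spatial scale present. This simplification is what confines the argument to $p_i>2$. We select trees using only the function whose matrix $L_i$ is smallest. Each of the other functions is measured pointwise, by a quantity $\V_q$ whose bounds are unaffected by linear changes of variable. This quantity is a square function relative of the variation norm Carleson operator \cite{OSTTW}. Its estimate is close in spirit to the embedding theorems of \cite{DT,DO} and to the use of the John--Nirenberg inequality in \cite{De}. Measuring each function at its own scale is also a feature of \cite{UW}.

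We separate the trees by a variant of Fefferman's device \cite{Fe} of counting the tops above a tile. All trees are then estimated at once by a vector-valued paraproduct inequality, proved by summation by parts as in \cite{MTT2}. This inequality applies directly to spatially truncated sequences, so the phase plane projections of \cite{MTT,FST} are not needed. The tree selection follows \cite{LT,MTT1}, with the ordering of \cite{PT} when $d>1$.

We use without proof the basic Calder\'on--Zygmund theory, the Fefferman--Stein and Littlewood--Paley inequalities in $L^r(\ell^q)$ for $1<r,q<\infty$ (see \cite{Gr}), and multi-linear Marcinkiewicz interpolation \cite{Ja,GLLZ}.

\section{Discretization in frequency}\label{freq}

Sections \ref{freq}--\ref{selsec} prove the estimate in Theorem \ref{quasi}. Implicit constants may depend on $n,d,K$ and on the exponents in play.

Call the output index $o$, and relabel the indices so that $\|L_n\|$ is the smallest norm. Let $\J$ be the set of indices $i\ne o$ outside $\I$. A linear change of the variable $x$ replaces $L_i$ by $L_n^{-1}L_i$. So we may assume that $L_n$ is the identity and that $a_i:=\|L_i^{-1}\|^{-1}$ satisfies
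\begin{equation}\label{ai}
a_i\ge1/K,\qquad a_i|\xi|\le|L_i\xi|\le K^2a_i|\xi|,\qquad a_i\lesssim a_o\quad(i\in\J).
\end{equation}
Fix the constants
$$M:=100nd,\qquad A:=1000nK,\qquad H:=100A,\qquad R:=1000A,$$
and a power of two $D>2R$.

A \emph{frequency ball} is a ball $\omega=B(c,t)$ with $t\in2^\Z$ and $c\in\frac t{2d}\Z^d$. A \emph{bump} on $\omega$ is a smooth function $\varphi$ supported in $\omega$ with $|\partial^\alpha\varphi|\le t^{-|\alpha|}$ for $|\alpha|\le M$. We write $\pi_\varphi$ for the Fourier multiplier with symbol $\varphi$. The \emph{spectrum} of a function is the support of its Fourier transform.

Decompose $\tilde m$ smoothly into pieces on which $|(\tau_i-\tau_n)_{i<n}|/t$ lies in $[200nK,800nK]$, for $t\in2^\Z$. Split each piece further by a partition of unity subordinate to the products $\prod_iB(c_i,t/2)$ with $c_i\in\frac t{2d}\Z^d$. Expand each resulting piece in a Fourier series, multiplied by a tensor product of cutoffs to the balls $B(c_i,t)$. If $N_0$ is large, this writes $\tilde m$ as a series, with coefficients in $\ell^{1/n}$, of symbols which are sums of tensor products of bumps, one for each piece.

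Next sort the pieces into boundedly many classes, according to the vectors $(c_i-c_n)/t$, the residue of $c_n/t$ modulo $D\Z^d$, and the residue of $\log_2t$ modulo $\log_2D$. Note that $p>1/n$. After a dilation, and by Fatou's lemma, it suffices to treat the forms
\begin{equation}\label{model}
\Lambda(f_1,\dots,f_n):=\sum_{\omega\in\W}\int\prod_{i=1}^n\pi_{\omega,i}f_i,\qquad \pi_{\omega,i}:=\pi_{\varphi_{\omega,i}\circ L_i^{-1}} .
\end{equation}
Here $\W=\bigcup_j\W_j$ is a finite set of frequency balls. The balls in $\W_j$ have radius $D^j$, and their centres are $D^{j+1}$-separated. For $\omega\in\W_j$, the symbol $\varphi_{\omega,i}$ is a bump on the frequency ball $\omega_i:=\omega+D^j\zeta_i$, where the fixed vectors $\zeta_i$ satisfy
\begin{equation}\label{zeta}
\zeta_n=0,\qquad|\zeta_i|\le A,\qquad|\zeta_{i_0}|\ge100K\ \text{ for some }i_0<n .
\end{equation}

\begin{proposition}\label{restricted}
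Assume the hypotheses of Theorem \ref{quasi}. Given sets $E_1,\dots,E_n$ of finite positive measure, there is $E_o'\subseteq E_o$ with $|E_o'|\ge|E_o|/2$ such that
$$|\Lambda(f_1,\dots,f_n)|\lesssim|E_o|^{1-1/p}\prod_{i\ne o}|E_i|^{1/p_i}$$
whenever $|f_i|\le1_{E_i}$ for $i\ne o$ and $|f_o|\le1_{E_o'}$.
\end{proposition}

This says that the operator dual to \eqref{model} is of restricted weak type. The conditions \eqref{range} are open, and restricted weak type on an open set of H\"older tuples implies strong type there \cite{Ja,GLLZ}. So Proposition \ref{restricted} gives the estimate in Theorem \ref{quasi}.

\section{Discretization in space}

Let $\M$ be the uncentred maximal operator over axis-parallel cubes. For a half-open dyadic cube $I$ with centre $x_I$ and side $\ell(I)$, put
$$\rho_I(x):=\big(1+|x-x_I|^2/\ell(I)^2\big)^{-2d}.$$
Then $1/\rho_I$ is a polynomial, $\rho_I\lesssim(\M1_I)^4$, and $\rho_I\lesssim\rho_J$ if $I\subseteq J$. A non-negative sequence $(\beta_I)$ is \emph{Carleson} if $\sum_{I\subseteq J}\beta_I|I|\lesssim|J|$ for all dyadic $J$. A family of cubes is Carleson if its multiplicity function is.

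\begin{lemma}\label{JN}
Let $(\beta_I)$ be Carleson, let $U$ be the union of the cubes with $\beta_I\ne0$, and let $1\le s<\infty$. Then for every dyadic $J$
$$\Big\|\sum_I\beta_I\rho_I\Big\|_s\lesssim|U|^{1/s},\qquad\Big\|\rho_J\sum_{\ell(I)\le\ell(J)}\beta_I\rho_I^2\Big\|_s\lesssim|J|^{1/s}.$$
\end{lemma}

\begin{proof}
For $g\ge0$ we have $\int g\sum\beta_I\rho_I\lesssim\sum\beta_I|I|\inf_I\M g\lesssim\int_U\M g$, by the Carleson condition applied to the level sets of $\M g$. The first bound follows by duality. For the second, group the $I$ by the cube $J'\supseteq I$ of side $\ell(J)$, use $\rho_J\rho_I\lesssim\rho_J(x_{J'})$, and apply the first bound to each group.
\end{proof}

A dyadic cube of side $D^{-j}$ is called \emph{$D$-adic of generation $j$}. Fix a Schwartz function $\eta\ge0$ with integral one and spectrum in $B(0,\epsilon)$, where $\epsilon:=1/(8KD)$. For $I$ of generation $j$ put $\chi_I:=1_I*D^{jd}\eta(D^j\cdot)$. These functions sum to one in each generation, and $\chi_I\lesssim_\kappa\rho_I^\kappa$ for every $\kappa$.

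A \emph{region} is a family $\RR$ of $D$-adic cubes of generations $j\ge j_0$, where $j_0=-\infty$ is allowed, which contains the $D$-adic parent of each of its members of generation greater than $j_0$. A cube $I\in\RR$ belongs to the \emph{boundary} $\partial\RR$ if some cube of the next generation inside $3I$ is not in $\RR$. With a subscript $j$ denoting the generation, put
$$\chi_j^\RR:=\sum_{I\in\RR_j}\chi_I,\qquad b_j^\RR:=\sum_{I\in(\partial\RR)_j}\rho_I^4 .$$
The next lemma is a form of the boundary count in \cite[Section 4]{MTT}.

\begin{lemma}\label{boundary}
The family $\partial\RR$ is Carleson. For $j\ge j_0$, $I\in\RR_j$ and $\kappa\ge1$,
$$|\chi_{j+1}^\RR-\chi_j^\RR|\lesssim_\kappa(b_j^\RR)^\kappa,\qquad(1-\chi_j^\RR)\rho_I^{4\kappa}\lesssim_\kappa(b_j^\RR)^\kappa .$$
\end{lemma}

\begin{proof}
For $I\in(\partial\RR)_j$ choose $I'\subset3I$ of generation $j+1$ outside $\RR$. No descendant of $I'$ lies in $\RR$. Hence $\frac12I'$ misses the triple of every cube of $\RR$ of generation greater than $j+C$. So the cubes $\frac12I'$ have bounded overlap, which gives the Carleson property.

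Let $uD^{-j}$ be the distance from $x$ to the cubes of $(\partial\RR)_j$, so that $b_j^\RR(x)\gtrsim(1+u)^{-16d}$. If a cube of $\RR_j$ is not in the boundary, then it and its neighbours lie in $\RR$, together with all their children. By connectedness, the open ball $B(x,uD^{-j})$ either lies in both $\bigcup\RR_j$ and $\bigcup\RR_{j+1}$, or misses both. The two bounds now follow from the decay of $\eta$ and of $\rho_I$.
\end{proof}

Let $|f|\le1_E$ and fix a \emph{threshold} $0<h\le1$. Define
$$\dens(I):=\sup_{Q\supseteq I}\frac{|E\cap Q|}{|Q|},\qquad w(I):=\min\Big(1,\frac h{\dens(I)}\Big),$$
where $Q$ runs over axis-parallel cubes. Write $w_j(x):=w(I)$ if $x\in I$ and $I$ has generation $j$. The weight $w(I)$ does not decrease when $I$ is enlarged. Enlarging $Q$ shows that
\begin{equation}\label{slow}
\dens(I)\lesssim\big(1+\dist(I,I')/\ell(I)\big)^d\dens(I')\qquad(\ell(I')\le\ell(I)).
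\end{equation}
The same holds with a point $y$ in place of $I'$ and $\M1_E(y)$ in place of $\dens(I')$.

The $D$-adic cubes with $\dens(I)\le h$ form a region $\RR$. Put $Z_j:=\chi_j^\RR$, $z_j:=b_j^\RR$ and $z:=\sum_jz_j$. If $h=1$, then $Z_j=1$ and $z=0$. By \eqref{slow} we have $Z_j+z_j\lesssim w_j$, and every boundary cube lies in $\{\M1_E\gtrsim h\}$. Lemmas \ref{JN} and \ref{boundary} therefore give
\begin{equation}\label{Z}
Z_j\lesssim w_j,\qquad|Z_{j+1}-Z_j|\lesssim z_jw_j,\qquad\|z\|_s\lesssim(|E|/h)^{1/s}\quad(1\le s<\infty).
\end{equation}

We use the following convention. \emph{Any function attached to $f_i$ is first formed from $f_i\circ(L_i^t)^{-1}$, the set $L_i^tE_i$ and a threshold $h_i$, and is then composed with $L_i^t$.} This applies to $Z_{i,j}$, to $z_i$, to the maximal function $\M_i1_{E_i}$, and to the functions of the next section. It turns $\pi_\varphi f$ into $\pi_{\varphi\circ L_i^{-1}}f_i$. An inequality of the form $\|G\|_r\le C|E|^{1/r}$ keeps its constant under this operation. This is the source of all uniformity below.

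\begin{proposition}\label{core}
Let $1<p_i\le r_i<\infty$ and $\max(2,p_i')<q_i<\infty$ for $1\le i\le n$, with $\sum1/r_i=\sum1/q_i=1$. If $|f_i|\le1_{E_i}$ and $0<h_i\le1$, then
$$\Big|\sum_j\sum_{\omega\in\W_j}\int\prod_{i=1}^nZ_{i,j}\,\pi_{\omega,i}f_i\Big|\lesssim\prod_{i=1}^nh_i^{1/p_i}\Big(\frac{|E_i|}{h_i}\Big)^{1/r_i}.$$
\end{proposition}

We prove this in Section \ref{forestsec} and deduce Proposition \ref{restricted} in Section \ref{deduce}. A reader interested only in Theorem \ref{main} may take $h_i=1$ and $r_i=p_i$ throughout.

\section{Size and a pointwise phase space norm}

In this section we consider a single function $|f|\le1_E$ and a threshold $h$.

A \emph{tile} $P=(I_P,\omega_P)$ consists of a dyadic cube and a frequency ball $\omega_P=B(c_P,t_P)$ with $\ell(I_P)t_P=1$. Put
$$f^*(P):=\sup\{|\pi_\varphi f(x_{I_P})|:\varphi\text{ a bump on }\omega_P\}.$$
Multiplying the bump by a character shows that, for all $x$,
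\begin{equation}\label{shift}
|\pi_\varphi f(x)|\lesssim(1+t_P|x-x_{I_P}|)^Mf^*(P).
\end{equation}

A \emph{top} is a pair $T=(I_T,\tau_T)$ of a dyadic cube and a point of $\R^d$. It \emph{covers} $P$ if $I_P\subseteq I_T$ and $|\tau_T-c_P|\le Rt_P$. For a finite set $\P$ of tiles, let $\P^\lac(T)$ be the set of $P\in\P$ which are covered by $T$ and satisfy $|\tau_T-c_P|\ge2t_P$. Define
$$\size(\P)^2:=\sup_T\frac1{|I_T|}\sum_{P\in\P^\lac(T)}f^*(P)^2|I_P| .$$
Clearly $f^*(P)\le\size(\P)$ for $P\in\P$. The \emph{counting function} of a finite family of tops is $N:=\sum_T1_{I_T}$.

\begin{proposition}\label{select}
Apart from tiles with $f^*(P)=0$, any finite set of tiles is the disjoint union of sets $\P_{\delta,\lambda}$, indexed by powers of two $\delta\le1$ and $\lambda\lesssim\delta$, with the following properties. We have $\delta/2<\dens(I_P)\le\delta$ on $\P_{\delta,\lambda}$, and $\size(\P_{\delta,\lambda})\le\lambda$. Moreover $\P_{\delta,\lambda}$ is covered by a finite family of tops whose counting function obeys
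\begin{equation}\label{count}
\|N\|_r\lesssim_r\delta\lambda^{-2}(|E|/\delta)^{1/r}\qquad(0<r<\infty).
\end{equation}
The same holds with $3R$ in place of $R$ in the definitions.
\end{proposition}

We prove this in Section \ref{selsec}. It will be combined with the following sum of geometric series. If $0<a<\min(1/2,1/p')$ and $p\le r<\infty$, then
\begin{equation}\label{sum}
\sum_{\delta\le1}\min\Big(1,\frac h\delta\Big)\sum_{\lambda\lesssim\delta}\lambda\,(\delta\lambda^{-2})^a\Big(\frac{|E|}\delta\Big)^{1/r}\lesssim h^{1-a}\Big(\frac{|E|}h\Big)^{1/r}\le h^{1/p}\Big(\frac{|E|}h\Big)^{1/r}.
\end{equation}

For a frequency ball $\omega$, put $F(x,\omega):=w(I)f^*(I,\omega)$, where $(I,\omega)$ is the tile with $x\in I$. A finite set $\CC$ of frequency balls is \emph{lacunary} if there is a point $\tau$ with $3t\le|\tau-c|\le2Rt$ for all $B(c,t)\in\CC$. Define
$$\V_qf(x):=\sup\Big(\sum_\nu\Big(\sum_{\omega\in\CC_\nu}F(x,\omega)^2\Big)^{q/2}\Big)^{1/q}.$$
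The supremum is over all finite lists of lacunary sets $\CC_\nu$ for which the sets $\bigcup_{\omega\in\CC_\nu}2\omega$ are pairwise disjoint.

\begin{proposition}\label{embed}
If $1<p\le r<\infty$ and $\max(2,p')<q<\infty$, then
$$\|(1+z)\V_qf\|_r\lesssim h^{1/p}(|E|/h)^{1/r}.$$
\end{proposition}

\begin{proof}
By \eqref{Z} and H\"older's inequality with exponents $(2r,2r)$, we may omit the factor $1+z$. By monotone convergence we may set $F=0$ outside a finite set of tiles. Apply Proposition \ref{select} with $3R$. Let $\V$ be the analogue of $\V_qf$ which uses only the tiles of $\P:=\P_{\delta,\lambda}$ and omits the weight $w$. For the tops $T$ covering $\P$, put
$$s_T^2:=\sum_{P\in\P^\lac(T)}f^*(P)^21_{I_P},\qquad\Theta:=\max_T1_{I_T}(\lambda+s_T).$$
By the size bound and Lemma \ref{JN}, $\|\Theta\|_s^s\lesssim\lambda^s\sum_T|I_T|$ for $2\le s<\infty$. We claim that
\begin{equation}\label{pointwise}
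\V\lesssim N^{1/q}\Theta .
\end{equation}

Fix $x$ and lacunary sets $\CC_\nu$ as above. Let $\Q_\nu$ be the set of $P\in\P$ with $x\in I_P$ and $\omega_P\in\CC_\nu$, and let $y_\nu^2:=\sum_{P\in\Q_\nu}f^*(P)^2$.

First we show $y_\nu\lesssim\Theta(x)$. Let $\tau$ be the point associated with $\CC_\nu$. Take $P_0\in\Q_\nu$ of least radius $t_0$, and a top $T$ covering it. Then $|\tau_T-\tau|\le5Rt_0$, so every $P\in\Q_\nu$ with $t_P\ge5Rt_0$ lies in $\P^\lac(T)$. There are $O(1)$ other tiles in $\Q_\nu$, and each has $f^*(P)\le\lambda$.

Next, by disjointness, at most $N(x)$ of the sets $\bigcup_{\omega\in\CC_\nu}2\omega$ contain a frequency $\tau_T$ with $x\in I_T$. For each remaining $\nu$, every tile of $\Q_\nu$ lies in $\P^\lac(T)$ for any top $T$ covering it. Over these $\nu$ we therefore have $\sum y_\nu^2\le\sum_Ts_T(x)^2\le N(x)\Theta(x)^2$. Since $q>2$, the claim \eqref{pointwise} follows.

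By H\"older's inequality and \eqref{count}, for large $s$,
$$\|\V\|_r\lesssim\lambda(\delta\lambda^{-2})^{1/q+1/s}(|E|/\delta)^{1/r}.$$
On $\P_{\delta,\lambda}$ we have $w(I_P)\lesssim\min(1,h/\delta)$. We conclude by the triangle inequality and \eqref{sum}.
\end{proof}

For a ball $B$, let $\sigma(x,B)$ be the supremum of $(\sum_{\omega\in\CC}F(x,\omega)^2)^{1/2}$ over lacunary sets $\CC$ with $2\omega\subseteq B$ for all $\omega\in\CC$. If the balls $B_\nu$ are disjoint, then
\begin{equation}\label{sigmaV}
\sum_\nu\sigma(x,B_\nu)^q\le\V_qf(x)^q .
\end{equation}

\begin{lemma}\label{bumps}
Let $\varphi_j$ be smooth and supported in $B(\tau,30AD^j)$, with $|\partial^\alpha\varphi_j|\lesssim D^{-j|\alpha|}$ for $|\alpha|\le M$. Put $\sigma_l:=\sigma(\cdot,B(\tau,HD^l))$. Then $\sup_{j\le l}w_j|\pi_{\varphi_j}f|\lesssim\sigma_l$. If $\varphi_j(\tau)=0$ for all $j$, then also
$$\Big(\sum_{j\le l}w_j^2|\pi_{\varphi_j}f|^2\Big)^{1/2}\lesssim\sigma_l .$$
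\end{lemma}

\begin{proof}
Split $\varphi_j$ into $O(1)$ bounded multiples of bumps on balls of radius $D^j$. A single ball is a lacunary set, so \eqref{shift} gives the first bound.

If $\varphi_j(\tau)=0$, a dyadic partition of unity gives $\varphi_j=\sum_{k\ge0}2^{-k}\varphi_{j,k}$. Here $\varphi_{j,k}$ is a sum of $O(1)$ bounded multiples of bumps on balls $B(c,t)$ with $t=2^{-k}D^j$ and $14At\le|c-\tau|\le41At$. For fixed $k$, these balls form a lacunary set as $j$ ranges over any finite set of integers $j\le l$. Their doubles lie in $B(\tau,HD^l)$. The corresponding cubes have side at least $D^{-j}$, so their weights are at least $w_j$. Apply \eqref{shift} and sum in $k$.
\end{proof}

\section{The geometry of a forest}

To apply Proposition \ref{embed} we need trees which are disjoint in frequency above each point.

\begin{lemma}\label{layers}
Let $\P$ be a finite set of tiles with balls in $\W$, covered by a finite family of tops with counting function $N$. Then $\P$ is the disjoint union of \emph{layers} $\P_k^a$ and $\P_k^b$, $k\ge0$. Each layer is partitioned into \emph{trees} $\P_S$, indexed by a family of tops $S$ whose counting function is at most $N1_{\{N\ge2^k\}}$. We have $I_P\subseteq I_S$ for $P\in\P_S$, and the following hold.
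\begin{itemize}
\item[(a)] In $\P_k^a$ we have $10At_P<|\tau_S-c_P|\le Rt_P$ for $P\in\P_S$. The sets $I_P\times B(c_P,9At_P)$, $P\in\P_k^a$, are pairwise disjoint.
\item[(b)] In $\P_k^b$ we have $|\tau_S-c_P|\le20At_P$ for $P\in\P_S$, and $I_S$ is $D$-adic. Let $\RR_S$ be the region of $D$-adic cubes $I$ with $I_P\subseteq I\subseteq I_S$ for some $P\in\P_S$. The sets
$$\bigcup_{I\in\RR_S}I\times B(\tau_S,3H/\ell(I))$$
are disjoint for distinct $S$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\T_r(P)$ be the set of given tops $T$ with $I_P\subseteq I_T$ and $|\tau_T-c_P|\le rt_P$. Choose $k$ with $2^k\le\#\T_R(P)<2^{k+1}$. Put $P$ in $\P_k^a$ if $\#\T_{10A}(P)<2^k$, and in $\P_k^b$ otherwise.

(a) Assign $P$ to a top $T\in\T_R(P)\setminus\T_{10A}(P)$. Since $I_P\subseteq\{N\ge2^k\}$, we may replace each $T$ by the tops $(J,\tau_T)$, where $J$ runs over the maximal dyadic cubes in $I_T\cap\{N\ge2^k\}$. This gives the counting bound. Suppose the sets associated with $P,P'\in\P_k^a$ meet. If $t_P=t_{P'}$, then $P=P'$ by the separation of $\W$. If $t_P<t_{P'}$, then $I_{P'}\subset I_P$ and $B(c_P,Rt_P)\subseteq B(c_{P'},10At_{P'})$, because $D>2R$. Thus $\T_R(P)\subseteq\T_{10A}(P')$, contrary to the definition of $\P_k^a$.

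(b) Go through $\P_k^b$ in order of increasing radius. Suppose a previously selected tile $S$ has $I_P\subseteq I_S$ and $\T_{10A}(P)\cap\T_{10A}(S)\ne\emptyset$. Then assign $P$ to one such $S$. Otherwise select $P$ and assign it to itself. Regard a selected tile $S$ as the top $(I_S,c_S)$. Then $|\tau_S-c_P|\le20At_P$ for $P\in\P_S$. Selected tiles whose cubes meet have disjoint sets $\T_{10A}(S)$, each with at least $2^k$ elements. So the new counting function is an integer at most $2^{-k}N$, which gives the counting bound.

Suppose that $S\ne S'$, $I\in\RR_S$, $I'\in\RR_{S'}$, $I'\subseteq I$, and that the two associated balls meet. Choose $P\in\P_{S'}$ with $I_P\subseteq I'$. Then $|\tau_S-\tau_{S'}|\le6Ht_P$. Since $30A+6H\le R$, both $\T_{10A}(S)$ and $\T_{10A}(S')$ lie in $\T_R(P)$. These sets are disjoint, so $\#\T_R(P)\ge2^{k+1}$, a contradiction.
\end{proof}

The next lemma handles the tails of the spatial cutoffs.

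\begin{lemma}\label{colour}
Let $1\le H'\le H$, and consider a finite family of tops $S$. For $\nu$ in a finite set, let $I_\nu$ be a dyadic cube of side $1/t_\nu$, let $B_\nu=B(c_\nu,H't_\nu)$, and let $S(\nu)$ be a top with $I_\nu\subseteq I_{S(\nu)}$ and $|\tau_{S(\nu)}-c_\nu|\le Rt_\nu$. Assume that the family $(I_\nu)_{\nu:\,\xi\in3B_\nu}$ is Carleson, uniformly in $\xi$. Then there is a function $\mu$ with
$$\|\mu\|_s^s\lesssim_s\sum_S|I_S|\qquad(1\le s<\infty)$$
and the following property. For each $x$ there are sets $Y_\nu\subseteq[0,\mu(x)]$ of measure $\rho_{I_\nu}(x)^4$ such that, for each $y$, the balls $B_\nu$ with $y\in Y_\nu$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Put $\mu(x):=\sup_\xi\sum_{\nu:\,\xi\in2B_\nu}\rho_{I_\nu}(x)^4$. Choose the $Y_\nu$ in order of decreasing radius. If an earlier ball $B_{\nu'}$ meets $B_\nu$, then $c_\nu\in2B_{\nu'}$. So there is room to choose $Y_\nu$ disjoint from all such $Y_{\nu'}$.

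To bound $\mu$, put $\mu_S:=\sum\rho_{I_\nu}^2$, summed over the $\nu$ with $\tau_S\in3B_\nu$ and $\ell(I_\nu)\le\ell(I_S)$. Fix $x$, $\xi$ and $l\ge0$. Consider the indices $\nu$ with $\xi\in2B_\nu$ and $2^{-l-1}<\rho_{I_{S(\nu)}}(x)\le2^{-l}$. Let $\nu_0$ be one with least $t_\nu$, and put $S:=S(\nu_0)$. Those with $t_\nu\ge Ct_{\nu_0}$ occur in $\mu_S$. The others belong to $O(1)$ scales and contribute $O(1)$ to $\sum\rho_{I_\nu}^2$. Hence the sum of $\rho_{I_\nu}(x)^4$ over these indices is
$$\lesssim2^{-2l}(1+\mu_S(x))\lesssim2^{-l}\rho_{I_S}(x)(1+\mu_S(x)).$$
Thus $\mu\lesssim\max_S\rho_{I_S}(1+\mu_S)$, and Lemma \ref{JN} completes the proof.
\end{proof}

\section{Forest estimates}\label{forestsec}

We first state the paraproduct inequality. A sequence of functions $(g_j)$ is \emph{$a$-limited} if $g_j$ has spectrum in $\{|\xi|\lesssim aD^j\}$. It is \emph{$a$-lacunary} if $g_j$ has spectrum in $\{|\xi|\sim aD^j\}$.

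\begin{proposition}\label{para}
Let $\nu\ge1$, let $1<r_i,q_i<\infty$ for $0\le i\le\nu$ with $\sum1/r_i=\sum1/q_i=1$, and let $a_i>0$. Let $S$ range over a finite set, and put $X_i:=L^{r_i}(\ell^{q_i}_S)$. For each $S$ let $(g_{S,j})_j$ be $a_0$-lacunary. For $1\le i\le\nu$ let $(u^i_{S,j})_j$ be $a_i$-limited, with
$$u^i_{S,j}-u^i_{S,j-1}=y^i_{S,j}+e^i_{S,j},\qquad(y^i_{S,j})_j\ \text{ $a_i$-lacunary}.$$
Assume that all these functions lie in $L^1\cap L^\infty$ and vanish for large $|j|$. Then, uniformly in the $a_i$,
$$\Big|\sum_{S,j}\int g_{S,j}\prod_{i=1}^\nu u^i_{S,j}\Big|\lesssim\big\|\|g\|_{\ell^2_j}\big\|_{X_0}\prod_{i=1}^\nu\big\|\|u^i\|_{\ell^\infty_j}+\|y^i\|_{\ell^2_j}+\|e^i\|_{\ell^1_j}\big\|_{X_i}.$$
\end{proposition}

The proof is in Section \ref{parasec}. We now return to the setting of Proposition \ref{core}. Sizes will always refer to $f_n$. For a finite set $\P$ of tiles with balls in $\W$, write $t_P=D^{j_P}$ and
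$$\Lambda_\P:=\sum_{P\in\P}\int\chi_{I_P}\,\pi_{\omega_P,n}f_n\prod_{i<n}Z_{i,j_P}\,\pi_{\omega_P,i}f_i .$$

\begin{proposition}\label{forest}
Let $s$ be large, and put $1/r^*:=1/r_n-n/s$. If $\size(\P)\le\lambda$ and $\P$ is covered by tops with counting function $N$, then
$$|\Lambda_\P|\lesssim\lambda\,\|N\|_2^{2n/s}\,\|N^{1/q_n}\|_{r^*}\prod_{i<n}\|(1+z_i)\V_{q_i}f_i\|_{r_i}.$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{layers} and fix one layer, with tops $S$ and counting function $N_k$. Define
$$\frac1{\tilde r_i}:=\frac1{r_i}+\frac1s\quad(i<n),\qquad\frac1{\tilde r_n}:=\frac1{r^*}+\frac1s,\qquad X_i:=L^{\tilde r_i}(\ell^{q_i}_S),$$
so that $\sum1/\tilde r_i=1$. We shall construct non-negative functions $U_S^i$ such that the contribution of the layer is $O(\prod_i\|U^i\|_{X_i})$ and
\begin{align}
\|U^n\|_{X_n}&\lesssim\lambda\|N_k\|_1^{1/s}\|N^{1/q_n}\|_{r^*},\label{Un}\\
\|U^i\|_{X_i}&\lesssim\|N_k\|_1^{1/s}\|(1+z_i)\V_{q_i}f_i\|_{r_i}\qquad(i<n).\label{Ui}
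\end{align}
Since $\|N_k\|_1\le2^{-k}\|N\|_2^2$, the proposition then follows by summing in $k$.

For both kinds of layer put
$$U_S^n:=\rho_{I_S}^2\Big(\lambda^2+\sum_{P\in\P^\lac(S)}f_n^*(P)^2\rho_{I_P}^2\Big)^{1/2}.$$
By the size bound and Lemma \ref{JN}, $\|U_S^n/\rho_{I_S}\|_s\lesssim\lambda|I_S|^{1/s}$. Thus $U_S^n\le\Theta\rho_{I_S}$ for a single function $\Theta$ with $\|\Theta\|_s\lesssim\lambda\|N_k\|_1^{1/s}$. The Fefferman--Stein inequality and $\rho_I\lesssim(\M1_I)^4$ give
$$\Big\|\Big(\sum_S\rho_{I_S}^{q_n}\Big)^{1/q_n}\Big\|_{r^*}\lesssim\|N_k^{1/q_n}\|_{r^*},$$
and \eqref{Un} follows. We also note from \eqref{shift} that, for every $\kappa$,
\begin{equation}\label{fn}
|\chi_{I_P}\pi_{\omega_P,n}f_n|\lesssim_\kappa f_n^*(P)\rho_{I_P}^\kappa .
\end{equation}

\medskip\noindent\emph{Layers of type} (a). For $i<n$ put
$$U_S^i(x):=\Big(\sum_{P\in\P_S}\rho_{I_P}(x)^4F_i\big(x,(\omega_P)_i\big)^2\Big)^{1/2}.$$
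Here $\P_S\subseteq\P^\lac(S)$. By \eqref{Z}, \eqref{shift}, \eqref{fn} and the Cauchy--Schwarz inequality, $|\Lambda_{\P_S}|\lesssim\int\prod_iU_S^i$. H\"older's inequality gives the required bound for the layer.

By Lemma \ref{layers}(a), we may apply Lemma \ref{colour} to the cubes $I_P$ and the balls $B(c_P,3At_P)$. Fix $x$ and $y$. The sets $\CC_S:=\{(\omega_P)_i:P\in\P_S,\ y\in Y_P\}$ are lacunary, by \eqref{zeta}, and the doubles of all their balls are disjoint. Integrating in $y$ and using Minkowski's inequality in $\ell^{q_i/2}$, we get
$$\|U_S^i\|_{\ell^{q_i}_S}^2\le\mu\,(\V_{q_i}f_i)^2 .$$
As $\|\mu^{1/2}\|_s\lesssim\|N_k\|_1^{1/s}$, this proves \eqref{Ui}.

\medskip\noindent\emph{Layers of type} (b). We often omit $S$ from the notation. Let $j_0$ be the generation of $I_S$, and let $\chi_j,b_j$ be the functions associated with the region $\RR_S$. They vanish for $j<j_0$ and for large $j$. For $i<n$ put
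$$\sigma_l^i:=\sigma_i\big(\cdot,B(\tau_S,HD^l)\big),\qquad U_S^i:=(1+z_i)\sum_lb_l\sigma_l^i .$$

To prove \eqref{Ui}, apply Lemma \ref{colour} to the indices $\nu=(S,I)$ with $I\in\partial\RR_S$, and to the balls $B(\tau_S,H/\ell(I))$. We check the Carleson hypothesis. Fix $\xi$, and consider the cubes $I\in\RR_S$ with $\xi\in B(\tau_S,3H/\ell(I))$. By Lemma \ref{layers}(b), such cubes belonging to different $S$ are disjoint. Inside any given cube, apply Lemma \ref{boundary} to the maximal ones for each $S$, and sum. This gives the hypothesis. For fixed $x$ and $y$, the balls with $y\in Y_\nu$ are disjoint, so at most one belongs to each $S$. By \eqref{sigmaV} and Minkowski's inequality in $y$,
$$\|U_S^i\|_{\ell^{q_i}_S}\le\mu\,(1+z_i)\V_{q_i}f_i,$$
and \eqref{Ui} follows.

It remains to estimate the layer. For a symbol $\varphi$ write
$$[\varphi]_i:=\e(-x\cdot L_i\tau_S)\,\pi_{\varphi\circ L_i^{-1}}f_i .$$
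The $n$ characters have product one, because $\sum L_i=0$. By the separation of $\W$, at most one ball $\omega=B(c_j,D^j)$ of each radius occurs in $\P_S$. Put $\varphi_{j,i}:=\varphi_{\omega,i}$ for this ball, and $\varphi_{j,i}:=0$ if there is none. Define
$$v_j^n:=\sum_{P\in\P_S,\ j_P=j}\chi_{I_P}[\varphi_{j,n}]_n,\qquad v_j^i:=\chi_jZ_{i,j}[\varphi_{j,i}]_i\quad(i<n).$$
By \eqref{fn} and Lemma \ref{boundary}, $(1-\chi_j^{n-1})|v_j^n|\lesssim\lambda\rho_{I_S}^2b_j^{n-1}$. By \eqref{Z} and Lemma \ref{bumps}, $Z_{i,j}|[\varphi_{j,i}]_i|\lesssim\sigma_j^i$. Hence
\begin{equation}\label{insert}
\Lambda_{\P_S}=\sum_j\int\prod_{i=1}^nv_j^i+O\Big(\int\prod_{i=1}^nU_S^i\Big).
\end{equation}

Fix a smooth function $\theta$ supported in $B(0,1)$ and equal to one on $B(0,1/2)$. Put $\theta_j:=\theta(D^{-j}(\cdot-\tau_S))$. For $i<n$ let $\gamma_j^i:=\varphi_{j,i}(\tau_S)$, so that $|\gamma^i_j|\le1$, and define
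\begin{align*}
u_j^i&:=\chi_jZ_{i,j}[\theta_j]_i,& \tilde v_j^i&:=\chi_jZ_{i,j}[\varphi_{j,i}-\gamma_j^i\theta_j]_i,\\
y_j^i&:=\chi_jZ_{i,j}[\theta_j-\theta_{j-1}]_i,& e_j^i&:=(\chi_jZ_{i,j}-\chi_{j-1}Z_{i,j-1})[\theta_{j-1}]_i .
\end{align*}
Then $v_j^i=\gamma_j^iu_j^i+\tilde v_j^i$ and $u_j^i-u_{j-1}^i=y_j^i+e_j^i$. The spectrum of $\chi_jZ_{i,j}$ lies in $B(0,\epsilon D^j)+L_iB(0,\epsilon D^j)$. By \eqref{ai} and the choice of $\epsilon$, the sequence $u^i$ is $a_i$-limited and $y^i$ is $a_i$-lacunary. We claim that
\begin{equation}\label{semi}
\|u^i\|_{\ell^\infty_j}+\|\tilde v^i\|_{\ell^2_j}+\|y^i\|_{\ell^2_j}+\|e^i\|_{\ell^1_j}\lesssim U_S^i .
\end{equation}
By telescoping and Lemma \ref{boundary}, $\chi_j\lesssim\sum_{l\ge j}b_l$. So for any numbers $\alpha_j$, Minkowski's inequality gives
$$\|\chi_j\alpha_j\|_{\ell^2_j}\lesssim\sum_lb_l\Big(\sum_{j\le l}|\alpha_j|^2\Big)^{1/2},$$
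and likewise for $\ell^\infty$. The symbols in $\tilde v^i_j$ and $y^i_j$ vanish at $\tau_S$. Thus \eqref{Z} and Lemma \ref{bumps} bound the first three terms of \eqref{semi}, and also $e^i_{j_0}$. For $j>j_0$, Lemma \ref{boundary}, \eqref{Z} and Lemma \ref{bumps} give
$$|e_j^i|\lesssim(b_{j-1}+\chi_jz_{i,j-1})\,\sigma_{j-1}^i .$$
Since $\chi_j\sigma^i_{j-1}\lesssim\sum_lb_l\sigma_l^i$, summing in $j$ proves \eqref{semi}.

We split the scales occurring in $\P_S$ into two classes, and define a sequence $g$ for each class, equal to zero at all other scales.

If $|\tau_S-c_j|\ge2D^j$, put $g_j:=v_j^n$. This sequence is $1$-lacunary. Its tiles lie in $\P^\lac(S)$, so \eqref{fn} gives $\|g\|_{\ell^2_j}\lesssim U_S^n$.

If $|\tau_S-c_j|<2D^j$, put $g_j:=v_j^nv_j^{i_0}$. Now $v_j^n$ has spectrum in $B(0,4D^j)$. By \eqref{ai} and \eqref{zeta}, $v_j^{i_0}$ has spectrum in $\{90Ka_{i_0}D^j\le|\xi|\lesssim a_{i_0}D^j\}$. So $g$ is $a_{i_0}$-lacunary. Moreover $\gamma_j^{i_0}=0$ and $|v^n_j|\lesssim\lambda\rho_{I_S}^2$, whence $\|g\|_{\ell^2_j}\lesssim U_S^nU_S^{i_0}$ by \eqref{semi}.

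For either class, expand each factor of \eqref{insert} not used in $g$ as $\gamma_j^iu_j^i+\tilde v_j^i$. There is at least one such factor, since $n\ge3$. A term containing some $\tilde v^i$ is $O(\int\prod_iU_S^i)$, by the Cauchy--Schwarz inequality in $j$ and \eqref{semi}. In the remaining term, absorb the numbers $\gamma_j^i$ into $g_j$, sum over $S$, and apply Proposition \ref{para}. By \eqref{semi} and H\"older's inequality, the total is $O(\prod_i\|U^i\|_{X_i})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Expand $Z_{n,j}$ into the functions $\chi_I$ with $\dens(I)\le h_n$. By dominated convergence it suffices to bound $\Lambda_\P$ for finite sets of tiles with such cubes. Apply Proposition \ref{select} to $f_n$; only $\delta<2h_n$ occur. Propositions \ref{forest} and \ref{embed} and the bound \eqref{count} give
$$|\Lambda_{\P_{\delta,\lambda}}|\lesssim\lambda(\delta\lambda^{-2})^{1/q_n+2n/s}\Big(\frac{|E_n|}\delta\Big)^{1/r_n}\prod_{i<n}h_i^{1/p_i}\Big(\frac{|E_i|}{h_i}\Big)^{1/r_i}.$$
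For $s$ large, \eqref{sum} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{para}}\label{parasec}

We omit $S$ from the notation. The partial sums $G_j:=\sum_{l\le j}g_l$ obey
\begin{equation}\label{LP}
\big\|\sup_j|G_j|\big\|_{X_0}\lesssim\big\|\|g\|_{\ell^2_j}\big\|_{X_0}.
\end{equation}
To see this, split $j$ into boundedly many residue classes in which the annuli are well separated. In each class a partial sum is a smooth low frequency projection of the full sum, so it is dominated by the maximal function of the full sum. Now use the Fefferman--Stein inequality and the dual form of the Littlewood--Paley inequality in $X_0$.

We induct on $\nu$, for all values of the constants in the spectral conditions. With no factors $u^i$ the sum vanishes, because $\int g_j=0$. Let $\nu\ge1$, and let $C_1$ be large in terms of those constants.

Suppose first that $a_i\le C_1a_0$ for some $i\ge1$. For a large constant $l$, the sequence $g_ju^i_{j-l}$ is $a_0$-lacunary. Replacing $u_j^i$ by $u^i_{j-l}$ causes an acceptable error, by H\"older's inequality and the bound
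$$\sum_j|g_j|\,|u_j^i-u_{j-l}^i|\le l\,\|g\|_{\ell^2_j}\big(\|y^i\|_{\ell^2_j}+\|e^i\|_{\ell^1_j}\big).$$
Apply the induction hypothesis to $g_ju^i_{j-l}$ and the other $\nu-1$ factors, with exponents $1/r_0+1/r_i$ and $1/q_0+1/q_i$ for the new lacunary sequence.

Suppose now that $a_i>C_1a_0$ for all $i\ge1$. Summation by parts gives
$$\sum_jg_j\prod_iu_j^i=-\sum_{i=1}^\nu\sum_jG_{j-1}(y_j^i+e_j^i)\prod_{i'<i}u_j^{i'}\prod_{i'>i}u_{j-1}^{i'} .$$
The terms with $e_j^i$ are acceptable by \eqref{LP} and H\"older's inequality. Since $C_1$ is large, the sequence $G_{j-1}y_j^i$ is $a_i$-lacunary. Its $\ell^2_j$ norm is at most $\sup_j|G_j|\,\|y^i\|_{\ell^2_j}$. The other $\nu-1$ factors, shifted or not, satisfy the hypotheses of the proposition. The induction hypothesis, H\"older's inequality and \eqref{LP} finish the proof. \qed

\section{Deducing Proposition \ref{restricted} from Proposition \ref{core}}\label{deduce}

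We first choose the exponents. If $p>1$, we may assume that $\I$ contains all $i\ne o$. Put $p_o:=p'$ and $r_i:=p_i$ for all $i$. At most one $p_i$ is less than $2$ and $n\ge3$, so
\begin{equation}\label{room}
\sum_{i=1}^n\min(1/2,1/p_i')>1 .
\end{equation}
If $p\le1$, put $r_i:=p_i$ for $i\in\I$. By the second condition in \eqref{range}, we can choose finite $r_i\ge p_i$ for $i\in\J$ with $1/2\le\sum_{i\ne o}1/r_i<1$. Define $p_o=r_o\ge2$ by $\sum_i1/r_i=1$. Then \eqref{room} follows from the first condition in \eqref{range}. In both cases there are finite $q_i>\max(2,p_i')$ with $\sum1/q_i=1$.

Put $h_i:=\min(1,C|E_i|/|E_o|)$ for $i\in\J$, and $h_i:=1$ otherwise. Let
$$\Omega_i:=\{\M_i1_{E_i}>h_i\},\qquad\Omega:=\bigcup_{i\in\J}\Omega_i,\qquad E_o':=E_o\setminus\Omega .$$
For large $C$ we have $|\Omega|\le|E_o|/2$. With these choices, the right side in Proposition \ref{core} is $O(|E_o|^{1-1/p}\prod_{i\ne o}|E_i|^{1/p_i})$. Since $0\le Z_{i,j}\le1$, it remains to prove the same bound for
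\begin{equation}\label{error}
\sum_{i\in\J}\sum_j\int(1-Z_{i,j})\sum_{\omega\in\W_j}\prod_{i'=1}^n|\pi_{\omega,i'}f_{i'}| .
\end{equation}

We treat each scale separately. If $\varphi_\omega$ are bumps on disjoint balls of radius $D^j$ and $2\le q\le\infty$, then
\begin{equation}\label{HY}
\Big(\sum_\omega|\pi_{\varphi_\omega}f(x)|^q\Big)^{1/q}\lesssim\Big(D^{jd}\int\frac{|f(y)|^{q'}\,dy}{(1+D^j|x-y|)^{M/2}}\Big)^{1/q'}.
\end{equation}
Indeed, multiply the kernels by the polynomial $(1+D^{2j}|x-y|^2)^{M/4}$, and divide $f$ by it. The new kernels still have disjoint spectra. Their $L^\infty$ and $L^2$ norms are $O(D^{jd})$ and $O(D^{jd/2})$. Interpolating between the resulting $L^1\to\ell^\infty$ and $L^2\to\ell^2$ bounds gives \eqref{HY}.

Put $\vartheta_j(x):=1+a_oD^j\dist(x,\Omega^c)$. Recall that $q_i'<p_i$, that $a_i\lesssim a_o$ for $i\in\J$, and that $f_o=0$ on $\Omega$. By \eqref{HY} and \eqref{slow},
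$$\|\pi_{\omega,i}f_i\|_{\ell^{q_i}(\W_j)}\lesssim\begin{cases}(\M_i1_{E_i})^{1/q_i'}&i\in\I,\\ h_i^{1/p_i}\vartheta_j^{\,d}&i\in\J,\\ \vartheta_j^{-nd-1}&i=o.\end{cases}$$
Define $1\le s<\infty$ by $1/s:=1-\sum_{i\in\I}1/p_i$. By H\"older's inequality and the maximal theorem, \eqref{error} is at most a constant times
$$\prod_{i\in\J}h_i^{1/p_i}\prod_{i\in\I}|E_i|^{1/p_i}\sum_{i\in\J}\Big\|\sum_j(1-Z_{i,j})\vartheta_j^{-1}\Big\|_s .$$
It suffices to bound the last norm by $C|\Omega_i|^{1/s}\lesssim|E_o|^{1/s}$.

Work in the coordinates $L_i^tx$. There $\vartheta_j\gtrsim1+D^j\dist(\cdot,\Omega_i^c)$, and $1-Z_{i,j}$ is a sum of functions $\chi_I$ with $I\subseteq\Omega_i$. So the function in question is
$$\lesssim\sum_{I\subseteq\Omega_i}\beta_I\rho_I,\qquad\beta_I:=\big(1+\dist(I,\Omega_i^c)/\ell(I)\big)^{-1}.$$
If $J\subseteq\Omega_i$ is dyadic, then $\dist(I,\Omega_i^c)\ge\dist(I,J^c)$ for $I\subseteq J$. Hence
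$$\sum_{I\subseteq J}\beta_I|I|\lesssim|J|\sum_{l\ge0}(1+l)2^{-l}\lesssim|J| .$$
Passing to maximal cubes shows that $(\beta_I)_{I\subseteq\Omega_i}$ is Carleson, and Lemma \ref{JN} gives the bound. \qed

\section{Proof of Proposition \ref{select}}\label{selsec}

The argument works for any constant $R\ge2$. Fix $\delta$, and let $\P$ consist of the given tiles with $\delta/2<\dens(I_P)\le\delta$. Call their cubes \emph{occupied}. By passing to maximal occupied subcubes, we see that the size of any subset of $\P$ may be computed using only tops with occupied cubes. For occupied $J$ we have
\begin{equation}\label{local}
\|f\rho_J\|_1+\|f\rho_J\|_2^2\lesssim\delta|J| .
\end{equation}

For each $P$ choose a function $\phi_P$, coming from a bump on $\omega_P$, with $\langle f,\phi_P\rangle\ge f^*(P)/2$. For $I_P\subseteq J$ put $\psi_P:=\phi_P/\rho_J$. Then $\langle f,\phi_P\rangle=\langle f\rho_J,\psi_P\rangle$. As $1/\rho_J$ is a polynomial, $\psi_P$ has spectrum in $\omega_P$. Also $|\psi_P|\lesssim|I_P|^{-1}\rho_{I_P}^2$.

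\medskip\noindent\emph{The initial size.} We show that $\size(\P)\lesssim\delta$. Let $T=(J,\tau)$ with $J$ occupied. For $P\in\P^\lac(T)$, the function $\e(-\tau\cdot x)\psi_P$ has mean zero, and its gradient is $O(t_P|I_P|^{-1}\rho_{I_P}^2)$. There are $O(1)$ such tiles for each cube. By Calder\'on--Zygmund theory, the square function
$$g\mapsto\Big(\sum_{P\in\P^\lac(T)}|\langle g,\psi_P\rangle|^21_{I_P}\Big)^{1/2}$$
is of weak type $(1,1)$. By \eqref{local}, the sum $\sum_{P\in\P^\lac(T)}f^*(P)^21_{I_P}$ exceeds $C\delta^2$ on at most half of $J$. Consider the maximal cubes $J'$ for which the terms with $I_P\supseteq J'$ already sum to more than $C\delta^2$. Their total measure is at most $|J|/2$. The tiles not lying over any of them contribute at most $C\delta^2$ at each point. Hence $\size(\P)^2\le C\delta^2+\size(\P)^2/2$, as required.

\medskip\noindent\emph{Selection.} Suppose the tiles that remain have size at most $\lambda$. We remove a set $\P_{\delta,\lambda}$ so that the rest has size at most $\lambda/2$. Iterating from $\lambda\sim\delta$ will prove the proposition.

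Fix a set of $k_0$ unit vectors such that each $\xi$ has $\xi\cdot u\ge\frac34|\xi|$ for one of them. Treat these vectors $u$ in turn. For a top $T$ with occupied cube, let $\Q_T$ be the set of remaining tiles in $\P^\lac(T)$ with $(c_P-\tau_T)\cdot u\ge\frac32t_P$. Call $T$ \emph{eligible} if
\begin{equation}\label{eligible}
\sum_{P\in\Q_T}f^*(P)^2|I_P|\ge\lambda^2|I_T|/(4k_0).
\end{equation}
Select an eligible top for which $\tau_T\cdot u$ is within $\frac1{10}\min_Pt_P$ of the supremum. Record $\Q_T$, remove all tiles covered by $T$, and repeat until no top is eligible. After all $u$ have been treated, the remaining size is at most $\lambda/2$.

We claim that for each $u$ and each occupied $J$, the selected tops obey
\begin{equation}\label{packing}
\sum_{T:\,I_T\subseteq J}|I_T|\lesssim\delta\lambda^{-2}|J| .
\end{equation}
All $I_T$ are occupied, so \eqref{packing} extends to all dyadic $J$. They lie in $\{\M1_E>\delta/2\}$, which has measure $O(|E|/\delta)$. So Lemma \ref{JN} gives \eqref{count} for $r\ge1$, and H\"older's inequality gives it for $r<1$.

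\medskip\noindent\emph{Proof of \eqref{packing}.} Put $C_0:=10(R+3)$. For selected $T,T'$ and $P\in\Q_T$, $P'\in\Q_{T'}$, we have
\begin{equation}\label{strong}
t_{P'}\ge C_0t_P,\quad\dist(\omega_P,\omega_{P'})\le2t_P\quad\Longrightarrow\quad I_{P'}\cap I_T=\emptyset .
\end{equation}
Indeed, here $|\tau_T-c_{P'}|\le1.1\,t_{P'}$, so $\tau_T\cdot u\ge\tau_{T'}\cdot u+0.4\,t_{P'}$. Thus $T$ was selected strictly before $T'$, and so it does not cover $P'$. As $\ell(I_{P'})<\ell(I_T)$, the two cubes are disjoint.

Fix $P\in\Q_T$, and consider the recorded tiles $P'$ with $t_{P'}\ge C_0t_P$ whose balls meet $\omega_P$. By \eqref{strong} their cubes lie outside $I_T$. Applying \eqref{strong} to pairs of them shows that these cubes have bounded overlap.

In what follows, sums run over the selected $T$ with $I_T\subseteq J$ and over $P\in\Q_T$. Put $X:=\sum f^*(P)^2|I_P|$, so that $\lambda^2\sum|I_T|\lesssim X$ by \eqref{eligible}. Then
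$$X\lesssim\|f\rho_J\|_2\,\Big\|\sum f^*(P)|I_P|\psi_P\Big\|_2 .$$
Expand the square of the last norm. Only pairs with intersecting balls contribute, and for $t_{P'}\ge t_P$ we have
$$|I_P||I_{P'}||\langle\psi_P,\psi_{P'}\rangle|\lesssim\int_{I_{P'}}\rho_{I_P}.$$
Pairs of comparable radius contribute $O(X)$, by Schur's test. By the preceding paragraph and $f^*\le\lambda$, the other pairs contribute at most a constant times
$$\lambda^2\sum_T\sum_{P\in\Q_T}\int_{\R^d\setminus I_T}\rho_{I_P}\lesssim\lambda^2\sum_T|I_T|\lesssim X .$$
Here the tiles of $\Q_T$ with side $2^{-l}\ell(I_T)$ contribute $O(2^{-l}|I_T|)$ to the inner sum. Hence $X\lesssim\|f\rho_J\|_2^2$, and \eqref{local} gives \eqref{packing}. \qed

\section{Counterexamples}

We return to the labelling of the introduction. In the first three examples the $L_i$ are scalars $v_i$. The letter $c$ denotes a small constant ensuring \eqref{symbol}.

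\medskip\noindent\emph{The boundary in Theorem \ref{main}.} If some exponent is $1$ or $\infty$, then by symmetry we may assume $p_n=\infty$. Let $v_n=1$, and let $|v_i|\to\infty$ for $i<n$. For a unit vector $u$, take
$$\tilde m(\tau):=c\,u\cdot(\tau_n-\tau_1)\Big(\sum_i|\tau_i-\tau_1|^2\Big)^{-1/2}.$$
Then $\Lambda_m$ converges to a non-zero multiple of $\int f_1\cdots f_{n-1}\,\mathsf Rf_n$, where $\mathsf R$ is a Riesz transform. So \eqref{holder} would give $\|\mathsf Rf\|_\infty\lesssim\|f\|_\infty$, which is false.

\medskip\noindent\emph{The second condition in \eqref{range}.} We may assume $\#\I\ge2$. Let $v_i=1$ for $i\notin\I$, and let $|v_i|\to\infty$ for $i\in\I$. Take $\tilde m=c\prod\varphi_i(\tau_i)$. For $i<n$, the smooth function $\varphi_i$ is supported in $B(0,1)$ with $\varphi_i(0)=1$, and $\varphi_n\ne0$ is even, smooth and supported in $\{3\le|\tau|\le4\}$. Then $T_m$ converges to
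$$c\,\pi_{\varphi_n}\Big(\prod_{i\in\I}f_i\prod_{i<n,\ i\notin\I}\pi_{\varphi_i}f_i\Big).$$
Take $f_i=\psi(\cdot/\varepsilon)$ for $i\in\I$, with a test function $\psi\ge0$. Fix the other $f_i$ with $\pi_{\varphi_i}f_i(0)\ne0$. A uniform bound gives $\varepsilon^d\lesssim\prod_{i\in\I}\varepsilon^{d/p_i}$ as $\varepsilon\to0$, so $\sum_{i\in\I}1/p_i\le1$.

\medskip\noindent\emph{The first condition in \eqref{range}.} This is the familiar single scale example. Let $v=(1,\dots,1,1-n)$, and choose $\zeta\notin\Delta$ with $\sum v_i\zeta_i=0$. Let $\Psi$ be a test function supported off $\Delta$ and equal to one near $\zeta$. Let $u\in\R^d$ be long, and let $\psi$ be a Schwartz function with spectrum close to $0$. Put
$$\tilde m:=c\sum_{\nu=1}^N\varepsilon_\nu\Psi\big(\cdot-\nu(u,\dots,u)\big),\qquad f_i:=\psi\sum_{\nu=1}^N\varepsilon_{i,\nu}\,\e\big(x\cdot(\zeta_i+\nu u)\big).$$
Take $\varepsilon_{i,\nu}=1$ if $p_i<2$, and suitable signs otherwise. Then $\|f_i\|_{p_i}\lesssim N^{\min(1/2,1/p_i')}$. Only the terms with the same $\nu$ in all $f_i$ contribute to $T_m$. By Khinchin's inequality, its $L^p$ norm is $\gtrsim N^{1/2}$ for suitable signs $\varepsilon_\nu$. This completes the proofs of Theorems \ref{main} and \ref{quasi}.

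\begin{proof}[Proof of Theorem \ref{rank}]
In the limit we produce a supremum over a large family of Mikhlin multipliers. Such maximal operators are not uniformly bounded, as was shown in \cite{CGHS}, and we adapt that mechanism.

We may assume $p_n<\infty$. A non-zero vector in $V$ has fewer than $k\le n-2$ vanishing coordinates. Hence the last basis vector $\mathbf e_n$ is not in $V$, and any two coordinates are linearly independent on $V^\perp$. So there are $v',v''\in V^\perp$ with $v'_n=0$, $v'_i\ne0$ for $i<n$, and $v''_n=1$. Put $v:=\kappa v'+v''$ with $\kappa\to\infty$.

Fix a large integer $J$. Since $k\ge2$, there is $\gamma\in V$ with $\gamma_n=0$ and $|\gamma|\gg2^J$. Split $[0,1]$ into $2^J$ equal intervals $I_\nu$ with centres $x_\nu$. Let $\varepsilon_{\nu,j}=\pm1$ be a sign of $\cos(2\pi2^jx_\nu)$. Since $|\cos\theta|+|\cos2\theta|\ge1/2$, we have
\begin{equation}\label{signs}
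\sum_{j=1}^J\varepsilon_{\nu,j}\cos(2\pi2^jx)\ge J/4-C\qquad(x\in I_\nu).
\end{equation}
Let $\Psi$ be a test function equal to one near $\pm\mathbf e_n$, supported in a small neighbourhood of these points which avoids $V$. The terms of
$$\tilde m(\tau):=c\sum_\nu\sum_{j=1}^J\varepsilon_{\nu,j}\Psi\big(2^{-j}(\tau-\nu\gamma)\big)$$
have disjoint supports, on which $\dist(\tau,V)\sim2^j$. So $\tilde m$ obeys the symbol estimates with $c$ independent of $J$.

Let $\psi\ge0$ be a Schwartz function with $\psi\ge1$ on $[0,1]$ and spectrum close to $0$. Let $0\le\psi_\nu\le1$ be smooth, supported in the interior of $I_\nu$, and equal to one on its middle half. Put
$$f_n:=\psi\sum_{j=1}^J\cos(2\pi2^jx),\qquad f_i:=\sum_\nu\psi_\nu\,\e(\nu v_i\gamma_ix)\quad(i<n).$$
Then $\|f_i\|_{p_i}\le1$ for $i<n$, and $\|f_n\|_{p_n}\lesssim J^{1/2}$ by lacunarity.

Expand $\Lambda_m$ as a sum over $(\nu_1,\dots,\nu_{n-1})$. Let $\xi_i$ denote the frequency variable of $\psi_{\nu_i}$. In each term the multiplier is
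$$\tilde m(\nu_1\gamma_1+\xi_1/v_1,\dots,\nu_{n-1}\gamma_{n-1}+\xi_{n-1}/v_{n-1},\xi_n).$$
Since $\tilde m$ is Lipschitz, deleting the $\xi_i/v_i$ causes an error $O(1/\kappa)$, with a constant depending on $J$ and $\gamma$. After this deletion, the term is the integral of $\prod_{i<n}\psi_{\nu_i}\e(\nu_iv_i\gamma_ix)$ against a Fourier multiplier applied to $f_n$. It vanishes unless all $\nu_i$ are equal. In that case the characters cancel, because $v\cdot\gamma=0$ and $\gamma_n=0$. Therefore, by \eqref{signs},
$$\lim_{\kappa\to\infty}\Lambda_m(f_1,\dots,f_n)=c\sum_\nu\int\psi_\nu^{\,n-1}\,\psi\sum_{j=1}^J\varepsilon_{\nu,j}\cos(2\pi2^jx)\,dx\gtrsim J .$$
For large $J$ this contradicts \eqref{holder}.
\end{proof}

\end{document}
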